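# Positive solutions of the Caffarelli–Kohn–Nirenberg equation in the whole Felli–Schneider region

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the positive solutions of the Euler–Lagrange equation of the Caffarelli–Kohn–Nirenberg inequality, in $\mathbb R^d$ and in convex cones, with no assumption at infinity. The result holds for every intrinsic dimension $n>2$ and in the whole Felli–Schneider region, including its boundary. When $n>d$ we need no assumption at the origin either: every positive solution, singular or not, is radial. The main tool is a two-point maximum principle with explicit barriers.

## 1. Introduction

Let $d\ge2$, $a<a_c:=\frac{d-2}2$ and $a\le b<a+1$, with $a<b$ if $d=2$. Put
$$n=\frac d{1+a-b},\qquad p=\frac{2n}{n-2},\qquad \alpha=\frac{2(a_c-a)}{n-2}.$$
Then $n>2$ and $n\ge d$, and $n=d$ exactly when $a=b$.

Let $\Sigma=\{r\omega:r>0,\ \omega\in\Omega\}$, where either $\Omega=\mathbb S^{d-1}$, or $\Omega\subset\mathbb S^{d-1}$ is a smooth domain and $\Sigma$ is convex. By a *solution* we mean a positive function $u\in C^2(\overline\Sigma\setminus\{0\})$ such that
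$$-\operatorname{div}(|x|^{-2a}\nabla u)=|x|^{-bp}u^{p-1}\ \text{ in }\Sigma,\qquad \partial_\nu u=0\ \text{ on }\partial\Sigma\setminus\{0\}.\tag{1}$$
A solution has *locally finite energy* if $|x|^{-2a}|\nabla u|^2+|x|^{-bp}u^p$ is integrable near $0$. By elliptic regularity, the positive weak solutions in $\mathcal D^{a,b}_{loc}$ considered in [CP] are of this kind. The standard examples are
$$u_\lambda(x)=\left(\frac{\alpha\sqrt{n(n-2)}\,\lambda}{\lambda^2+|x|^{2\alpha}}\right)^{\frac{n-2}2},\qquad\lambda>0 .$$
The Felli–Schneider region is defined by
$$\alpha^2\le\frac{d-1}{n-1}.\tag{FS}$$

### Previous results

Dolbeault, Esteban and Loss [DEL] proved that under (FS) the solutions in $\mathbb R^d$ with *globally* finite energy are the $u_\lambda$, up to translation if $a=b=0$. For $a\ge0$ and $\overline\Sigma=\mathbb R^d$, moving planes and moving spheres apply [CGS, CC, JLX]. Beyond these methods, the best results we know without global energy assumptions are the following.

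* Ciraolo and Polvara [CP] classified solutions of locally finite energy in $\mathbb R^d$ and in convex cones when $\frac52<n\le5$ and $\alpha^2\le\frac{d-2}{n-2}$. This is the condition used in their proof; the fraction is inverted in their introduction. It is strictly stronger than (FS) when $n>d$.
* Catino, Monticelli and Roncoroni [CMR] classified solutions of possibly infinite energy in $\mathbb R^d$ for $2<n<4$.
* Chen, Dai, Gui and Luo [CDGL] treated the unweighted quasilinear critical equation in general convex cones. For the Laplacian their range is $d=3,4$.

For the unweighted critical equation without boundary, the restrictions on the dimension were recently removed by Zhang [Z] for the quasilinear equation in $\mathbb R^d$, and by He, Sun and Wang [HSW] on complete manifolds with $\mathrm{Ric}\ge0$. These theorems do not cover weights or cones. Moreover, the curvature-dimension condition $CD(0,n)$ associated with (1) fails when $\alpha^2>\frac{d-2}{n-2}$. The recent quasilinear extension of [DEL] by Fan, Li and Zhang [FLZ] concerns optimizers.

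### New results

**Theorem A.** *Assume (FS). Every solution of (1) with locally finite energy equals $u_\lambda(x-x_0)$ for some $\lambda>0$. Here $x_0=0$, unless $a=b=0$, in which case $x_0\in\overline\Sigma\cap(-\overline\Sigma)$.*

This removes both restrictions in Theorems 1.1 and 1.2 of [CP]. For $a<b$, the hypothesis at the origin can be removed as well.

**Theorem B.** *Assume (FS) and $a<b$. Every solution of (1) is radial. More precisely, either $u=u_\lambda$, or $u=|x|^{a-a_c}w(\log|x|)$, where $w$ is a positive periodic (possibly constant) solution of*
$$w''=(a_c-a)^2w-w^{p-1}.\tag{2}$$

**Corollary C.** *Assume (FS) and $a<b$. If $u>0$ solves (1) only for $0<|x|<1$, then $\max_{|x|=r}u\,/\min_{|x|=r}u\to1$ as $r\to0$.*

Thus the Caffarelli–Gidas–Spruck symmetry theorem for singular solutions holds up to the Felli–Schneider curve. For $a<b$ and $\overline\Sigma=\mathbb R^d$, condition (FS) in Theorems A and B is sharp, since otherwise nonradial minimizers exist [CW, FS]. We make no claim about singular solutions when $a=b$; for $\overline\Sigma=\mathbb R^d$ these are treated in [CGS, JLX].

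### Method

To prove Theorem B we slide a family of moduli of continuity for the logarithm of the solution on a cylinder. Two-point maximum principles of this type are classical [IL, AC]. We move the two points at different speeds, which imitates the Kelvin transform in the method of moving spheres [LZ]. The main work is to construct barriers for $n>d$, where there is no exact conformal invariance. The argument does not use [DEL], and so also gives a new proof of their symmetry theorem.

For $a=b$ we use the $P$-function of [CFP, CP]. As in [Z, HSW], we go through a Schoen-type sup–inf estimate. On a cone this estimate has a short proof.

## 2. Reduction to a cylinder

In Sections 2–4 we assume $n>d$ and set
$$m=d-1,\qquad \kappa=\frac{n-1}m>1,\qquad L=\frac{\pi}{\sqrt\kappa}.$$
Let $S$ be $\mathbb S^m$ with its metric multiplied by $1/\kappa$, so that $S$ has diameter $L$. Let $\mathcal C=\mathbb R\times\overline\Omega\subset\mathbb R\times S$. Write
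$$u=|x|^{a-a_c}\varphi(s,\omega),\qquad s=\kappa^{-1/2}\log|x|,\qquad\omega=x/|x|,\qquad \varphi=e^{-\frac{n-2}2\psi}.$$
Put $\gamma=\alpha\sqrt\kappa$, so that (FS) says $\gamma\le1$. Equation (1) becomes
$$-\Delta\varphi+\tfrac{(n-2)^2}4\gamma^2\varphi=\kappa\varphi^{p-1}$$
with Neumann conditions. Equivalently, with $c_0=2\kappa/(n-2)$,
$$\Delta\psi=\tfrac{n-2}2\left(|\nabla\psi|^2-\gamma^2\right)+c_0e^{-2\psi}\ \text{ in }\mathcal C,\qquad\partial_\nu\psi=0\ \text{ on }\partial\mathcal C.\tag{3}$$

**Proposition 1.** *Let $0\le\gamma\le1$ and $c_0\ge0$. If $\psi\in C^2(\mathcal C)$ solves (3), and both $|\nabla\psi|$ and $c_0e^{-2\psi}$ are bounded, then $\psi$ depends only on $s$.*

We first deduce our results for $a<b$ from this proposition.

*Proof of Theorem B, and of Theorem A for $a<b$.* We claim that $\varphi$ is bounded. Otherwise the doubling lemma [PQS, Lemma 5.1] gives points $X_j$ such that $N_j=\varphi(X_j)^{(p-2)/2}\to\infty$ and $\varphi^{(p-2)/2}\le2N_j$ within distance $j/N_j$ of $X_j$. After rescaling by $N_j$, a subsequence converges to a positive solution of $-\Delta f=\kappa f^{p-1}$ in $\mathbb R^d$, or in a half-space with Neumann conditions. In the second case we reflect evenly.

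For $d\ge3$ we have $1<p-1<\frac{d+2}{d-2}$, and no such $f$ exists by the Liouville theorem of Gidas and Spruck [GS]. For $d=2$ none exists because positive superharmonic functions are constant. This proves the claim.

So $\varphi$ solves a linear Neumann problem with bounded potential. The Harnack inequality and gradient estimates, which are uniform in $s$, give $|\nabla\varphi|\le C\varphi$. By Proposition 1, $u=|x|^{a-a_c}w(\log|x|)$, where $w>0$ solves (2) on $\mathbb R$.

The energy $\frac12w'^2-\frac12(a_c-a)^2w^2+\frac1pw^p$ is constant. Orbits of positive energy change sign. Zero energy gives the $u_\lambda$, and negative energy gives periodic or constant $w$. In the last case
$$\int_{\Sigma\cap\{|x|<1\}}|x|^{-bp}u^p=|\Omega|\int_{-\infty}^0w^p=\infty,$$
so the energy is not locally finite. ∎

*Proof of Corollary C.* The same arguments bound $\varphi$ and $|\nabla\psi|$ for $s\le-1$. Given $s_j\to-\infty$, a subsequence of $\psi(s+s_j,\omega)-\psi(s_j,\omega_0)$ converges in $C^2_{loc}$. The limit satisfies the hypotheses of Proposition 1 for some $c_0\ge0$. Hence the oscillation of $\psi(s,\cdot)$ tends to $0$ as $s\to-\infty$. ∎

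## 3. The two-point maximum principle

For $X=(s,\omega)$ and $X'=(s',\omega')$ in $\mathbb R\times S$, put
$$\sigma=s-s',\qquad y=\operatorname{dist}_S(\omega,\omega')\in[0,L].$$
For a function $\phi(\sigma,y)$ we write $|D\phi|^2=\phi_\sigma^2+\phi_y^2$. This is the squared length of its gradient in $X$, and also of its gradient in $X'$.

**Proposition 2.** *There is $c_*=c_*(d,n)>0$ with the following property. For every compact interval $I\subset(0,\infty)$ there are $c>0$ and functions $G_B(\sigma,y)$, $B\in I$, which are smooth on $(\mathbb R\times S)^2$, vanish on the diagonal, and satisfy the conditions below. We write $\phi_B=\operatorname{arccosh}(1+G_B)$.*

1. *$G_B\ge c_*B(\cosh\sigma-1+y^2)$ and $G_B(0,y)\le2B$. If $m\ge2$, then $G_B$ is a smooth nonincreasing function of $\omega\cdot\omega'$.*
2. *$\phi_B-|\sigma|\to\infty$ as $|\sigma|\to\infty$, uniformly in $y$. Also $\phi_{B'}/\phi_B\to1$ uniformly off the diagonal as $B'\to B$.*
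3. *Let $\phi=\phi_B$ and $X\ne X'$. There are orthonormal bases $(e_i)$ at $X$ and $(e_i')$ at $X'$ such that the vectors $\xi_i=(e^{\phi/2}e_i,\,e^{-\phi/2}e_i')$ satisfy*
$$\sum_{i=1}^d\nabla^2\phi(\xi_i,\xi_i)\le(n-2)\sinh\phi\,\left(|D\phi|^2-1\right)-c\tanh\frac\phi2.\tag{4}$$

This is proved in Section 4.

*Proof of Proposition 1.* If $m=1$ we may assume that $\Omega$ is the whole circle. Indeed, even reflection gives a solution on a cylinder of circumference at most $2L$, and dilating it to circumference $2L$ only decreases $\gamma$ and $c_0$.

**Step 1: a first bound.** The mean $\bar\varphi(s)$ of $e^{-(n-2)\psi/2}$ over $\Omega$ satisfies $\bar\varphi''\le\frac{(n-2)^2}4\bar\varphi$. Hence $f=\bar\varphi'/\bar\varphi$ satisfies $f'\le\frac{(n-2)^2}4-f^2$ on $\mathbb R$. This forces $|f|\le\frac{n-2}2$, since otherwise $f$ would blow up in finite forward or backward time. Together with the bound on $\nabla\psi$, we get
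$$|\psi(X)-\psi(X')|\le\min\{|\sigma|+C,\ C(|\sigma|+y)\}.\tag{5}$$
So $\cosh(\psi(X)-\psi(X'))-1\le C_1(\cosh\sigma-1+y^2)$ for some $C_1$.

Fix $I=[B_0,B_1]$, where $c_*B_1\ge C_1$ and $B_0\in(0,B_1)$ is arbitrary. The set
$$\mathcal B=\{B\in I:\ \psi(X)-\psi(X')\le\phi_B\ \text{ on }\mathcal C\times\mathcal C\}$$
is closed and contains $B_1$.

**Step 2: $\mathcal B$ is open in $I$.** Let $C_0=\sup c_0e^{-2\psi}$, and fix $\varepsilon>0$ with $4C_0\varepsilon<c$. By property 2, it suffices to prove for $\phi=\phi_B$, $B\in I$, that
$$Z:=\psi(X)-\psi(X')-\phi\le\varepsilon\phi\ \text{ everywhere}\quad\Longrightarrow\quad Z\le0\ \text{ everywhere}.$$

Suppose $\sup Z>0$. By (5) and property 2, $Z$ is bounded above and tends uniformly to $-\infty$ as $|\sigma|\to\infty$. Let $\rho(X)=\sqrt{1+s^2}+\rho_0(\omega)$, where $\rho_0\ge0$ is smooth and $\partial_\nu\rho_0=1$ on $\partial\Omega$. For $t>0$, the function $Z-t\rho(X)-t\rho(X')$ attains its maximum at some pair $(X,X')$.

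As $t\to0$, the value of $Z$ at this pair tends to $\sup Z$. Therefore $(\sigma,y)$ stays in a compact set that does not contain $(0,0)$.

Neither point lies on $\partial\mathcal C$. Indeed, if $\omega\in\partial\Omega$, convexity gives $\nu(\omega)\cdot\omega'\le0$, so $\partial_\nu\phi\ge0$ by property 1. The outward derivative of the penalized function would be at most $-t$, which is impossible at a maximum. The same applies to $\omega'$.

The first and second derivatives of $\rho$ are bounded. At the maximum, both $|\nabla\psi(X)|^2$ and $|\nabla\psi(X')|^2$ therefore equal $|D\phi|^2+O(t)$, and
$$e^\phi\Delta\psi(X)-e^{-\phi}\Delta\psi(X')\le\sum_i\nabla^2\phi(\xi_i,\xi_i)+O(t).$$
By (3), the left side equals
$$(n-2)\sinh\phi\,(|D\phi|^2-\gamma^2)-c_0e^{-2\psi(X')}e^{-\phi}\left(1-e^{-2Z}\right)+O(t).$$
Now $\gamma\le1$, and $0\le e^{-\phi}(1-e^{-2Z})\le2\varepsilon\phi e^{-\phi}\le4\varepsilon\tanh(\phi/2)$. So (4) gives
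$$(c-4C_0\varepsilon)\tanh(\phi/2)\le O(t).$$
This is a contradiction for small $t$.

**Step 3.** It follows that $\mathcal B=I$. Taking $\sigma=0$ and $B=B_0$, we obtain
$$\cosh\big(\psi(s,\omega)-\psi(s,\omega')\big)\le1+2B_0 .$$
Since $B_0$ is arbitrarily small, $\psi$ depends only on $s$. ∎

## 4. Construction of the barriers

In the conformal case $n=d$, the function given by $\cosh\phi=(1+B)\cosh\sigma-B\cos y$ yields equality in (4) with $c=0$. Our barriers are deformations of it.

Primes denote $y$-derivatives. We write
$$\theta=\sqrt\kappa\,y,\qquad T=\tan(\theta/2),\qquad \Delta_yf=f''+(m-1)\sqrt\kappa\cot\theta\,f' .$$
Terms with the factor $m-1$ are absent when $m=1$.

### 4.1. Choice of the bases

Let $0<y<L$ and $\cosh\phi=1+G(\sigma,y)$. The product of $\mathbb R$ with the minimizing geodesic from $\omega'$ to $\omega$ is a flat, totally geodesic strip. Let $\mathbf n,\mathbf t$ be any orthonormal basis of the $(\sigma,y)$-plane, viewed as parallel fields on this strip.

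Take $(e_1,e_1')=(\mathbf n,-\mathbf n)$ and $(e_2,e_2')=(\mathbf t,\mathbf t)$. For $i\ge3$ take $e_i=e_i'$ orthogonal to $\omega$ and $\omega'$ in $\mathbb R^d$.

Along $\xi_1$ and $\xi_2$, the point $(\sigma,y)$ moves linearly, with velocities $2\cosh(\phi/2)\mathbf n$ and $2\sinh(\phi/2)\mathbf t$. Along $\xi_i$ for $i\ge3$, differentiating $\cos\theta=\omega\cdot\omega'$ gives $\dot y=0$ and $\ddot y=2\sqrt\kappa\,(\cosh\phi\cos\theta-1)/\sin\theta$. Therefore
$$\tfrac12\sum_i\nabla^2\phi(\xi_i,\xi_i)=(G+2)\phi_{\mathbf{nn}}+G\phi_{\mathbf{tt}}+(m-1)\sqrt\kappa\,(G\cot\theta-T)\phi_y .$$
We have $\sinh^2\phi=G(G+2)$ and $\sinh\phi\,D^2\phi=D^2G-\frac{G+1}{G(G+2)}DG\otimes DG$. It follows that
$$\sum_i\nabla^2\phi(\xi_i,\xi_i)-(n-2)\sinh\phi\,(|D\phi|^2-1)=\frac{2\mathcal E}{\sinh\phi},$$
where
$$\begin{aligned}\mathcal E={}&G(G_{\sigma\sigma}+\Delta_yG)-\tfrac n2|DG|^2+\tfrac{n-2}2G(G+2)-(m-1)\sqrt\kappa\,TG_y\\&+2G_{\mathbf{nn}}-\frac{G_{\mathbf n}^2}G+\frac{G_{\mathbf t}^2}{G+2}.\end{aligned}\tag{6}$$

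Since $G/\sinh\phi=\tanh(\phi/2)$, inequality (4) follows from $\mathcal E\le-cG$. It suffices to obtain this for $\sigma\ne0$ and $0<y<L$. The remaining pairs $X\ne X'$ are then covered by continuity and compactness of the set of orthonormal bases.

### 4.2. Reduction to one variable

Suppose $V(y)>0$, $V'>0$ and $V'^2=VW$, where $W$ is a function of $V$. Put $K=-dW/dV$, so that $V''=\frac12(W-KV)$. Let $\mu\ge1$ and $q\ge0$ be constants, with $q=0$ if $m\ge2$. We take
$$G=U+V,\qquad U=A\,\frac{\cosh\mu\sigma-1}{\mu^2},\qquad A=\text{const}-qV>0.\tag{7}$$
With $\ell=q/A$ and $Y=2A-2-V-W$, define
$$\begin{aligned}
E_0&=A+\Delta_yV-\tfrac n2W+\tfrac{n-2}2(V+2)-K-(m-1)\sqrt\kappa\,TV'/V,\\
E_1&=\Delta_yV+(n-1)(1+V-A)+(\mu^2-1)(1+V)+\ell V(nW-V''),\\
E_2&=\ell(W-V'')-\tfrac{n-2}2(\mu^2-1),\\
J&=-2\ell(W+V''),\qquad H=\frac1{2A}\Big[(K-1)W+Y+\frac{Y^2}{V+2}\Big],\\
\widetilde E_1&=E_1+\max\{0,\ J,\ J+H+1-\mu^2\}.
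\end{aligned}$$

**Lemma 3.** *For $\sigma\neq0$ and a suitable choice of $\mathbf n,\mathbf t$, we have $\mathcal E\le E_2U^2+\widetilde E_1U+E_0V$.*

*Proof.* We may assume $\sigma>0$. Put $\Lambda=\mu^2U+2A$. Then
$$U_\sigma^2=U\Lambda,\quad U_{\sigma\sigma}=\mu^2U+A,\quad U_y=-\ell V'U,\quad U_{yy}=-\ell V''U,\quad U_{\sigma y}=-\ell V'U_\sigma .$$
Let $N=(t_1,t_2)=(U/U_\sigma,\ V/V')$, so that $t_1^2=U/\Lambda$ and $t_2^2=V/W$. Choose $\mathbf n=N/|N|=(\cos\eta,\sin\eta)$ and $\mathbf t=(\sin\eta,-\cos\eta)$.

We compute $DG\cdot N=G-\ell UV$ and
$$2D^2G(N,N)=G+\mu^2Ut_1^2-KVt_2^2-4\ell UV-2\ell UV''t_2^2 .$$
Now use $(DG\cdot N)^2/G\ge G-2\ell UV$, together with $V=Wt_2^2$ and $V\cos^2\eta=(UW/\Lambda)\sin^2\eta$. After dividing by $|N|^2$ we obtain
$$2G_{\mathbf{nn}}-\frac{G_{\mathbf n}^2}G\le\mu^2U-KV+U\sin^2\eta\,\Big(J-\mu^2+\frac{KW}\Lambda\Big).$$
Next, $G_{\mathbf t}=t_1(\Lambda-W)\sin\eta+\ell UV'\cos\eta$, and $V'\cos\eta=Wt_1\sin\eta$. The cross term in $G_{\mathbf t}^2$ is thus at most $2\ell WU^2$. Since $G+2\ge2$,
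$$\frac{G_{\mathbf t}^2}{G+2}\le U\sin^2\eta\,\frac{(\Lambda-W)^2}{\Lambda(G+2)}+\ell WU^2+\tfrac12\ell^2VWU^2 .$$
The first line of (6) equals
$$G(\mu^2U+A+\Delta_yV-\ell V''U)-\tfrac n2\big[U\Lambda+VW(1-\ell U)^2\big]+\tfrac{n-2}2G(G+2)-(m-1)\sqrt\kappa\,TV'.$$
Add the last three displays and discard the term $-\frac{n-1}2\ell^2VWU^2$. This gives
$$\mathcal E\le E_2U^2+(E_1+\Gamma\sin^2\eta)U+E_0V,\qquad \Gamma=J-\mu^2+\frac{KW}\Lambda+\frac{(\Lambda-W)^2}{\Lambda(G+2)}.$$

Fix $y$ and regard $\Gamma$ as a function of $1/\Lambda\in[0,\frac1{2A}]$. Its last term is $(1-W/\Lambda)^2$ divided by $(G+2)/\Lambda$, which is a positive affine function of $1/\Lambda$. So $\Gamma$ is convex. Its endpoint values are $J$ and $J+H+1-\mu^2$, and the lemma follows. ∎

In the next two subsections we choose the data so that $E_0\le0$, $\widetilde E_1<0$ and $E_2\le0$. In both we write
$$k=\kappa-1>0,\qquad \tau=\frac B{1+B},\qquad V=2B(1-z),$$
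where $z=z(y)$ decreases from $1$ to $0$. All the estimates hold for $z\in[0,1]$, endpoints included.

### 4.3. The case $m\ge2$

Here $n>m+1\ge3$. Take
$$\delta=\frac{k\tau}m,\qquad z=\frac{(\kappa+\delta)(1+\cos\theta)}{2\kappa+\delta(1+\cos\theta)},\qquad A=1+\kappa B,\qquad\mu=1,\qquad q=0 .$$
Then $E_2=J=0$.

Put $g=\kappa+\delta(1-z)$ and $\chi=g/(\kappa+\delta)\in(0,1]$. We have $g(1-\chi)=\delta\chi z$, $\kappa T^2z=(\kappa+\delta)(1-z)$ and $z'=-\sqrt\kappa\,T\chi z$. These give
$$W=2Bg\chi z,\qquad K=g-3\delta\chi z,\qquad\sqrt\kappa\,TV'=gV,$$
$$\Delta_yV=B\big[mg(2z-1)+\delta\chi z(4-m-4z)\big].$$

**The term $E_0$.** Using $n-1=m\kappa$ and $kB=m\delta(1+B)$, we find
$$E_0=\delta z\Big\{3\chi-m(n-1)(1+B)+B\big[(1-z)(2m-n+4\chi)+\chi(nz-m)\big]\Big\}.$$
For fixed $\chi$, the square bracket is affine in $z$. At $z=1$ it equals $\chi(n-m)\le n$. At $z=0$ it is at most $2m-n+2\le n$. Hence
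$$E_0\le\delta z(1+B)\big(n-m(n-1)\big)\le0 .$$

**The term $\widetilde E_1$.** Since $(1-z)(2z-1)\le\frac18$ and $z(4-m-4z)\le\frac14$,
$$E_1=B\big[m\delta(1-z)(2z-1)+\delta\chi z(4-m-4z)-m\kappa k\big]\le kB\big(\tfrac\tau4-2\kappa\big).$$
We have $g\chi\ge\kappa^2/(\kappa+\delta)\ge1$ and $g\chi z\le gz\le z+k$. So $Y=2B(k+z-g\chi z)$ lies in $[0,2kB]$, and $0\le W\le2\kappa B$. Also $K-1\le k(1+\frac\tau2)$, $1/A\le1-\tau$ and $1+kB\le A$. Therefore
$$\max\{0,H\}\le\frac{kB}A\Big[\kappa\big(1+\tfrac\tau2\big)+1+kB\Big]\le kB\Big[\kappa\big(1-\tfrac\tau2\big)+1\Big].$$
Adding the two bounds gives $\widetilde E_1\le-k^2B$.

### 4.4. The case $m=1$

Now $\kappa=n-1$ and $k=n-2$. Take
$$\delta=\frac{k\tau}2,\qquad q=\frac{k^2(1-\tau)}{8\kappa},\qquad\mu^2=1+\frac{\delta(1-\tau)}2,\qquad A=(1+B)(1+\delta)+2qBz .$$
Let $z=\cos^2(\Theta/2)$, where $\Theta'=\sqrt{\kappa-\delta\cos\Theta}$ and $\Theta(0)=0$. Then $z$ is smooth, even and periodic in $y$. By Jensen's inequality, its half-period satisfies
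$$L_B=\int_0^\pi\frac{d\Theta}{\sqrt{\kappa-\delta\cos\Theta}}\ge L .$$
Since (6) does not involve $y$ explicitly when $m=1$, we can work on $[0,L_B]$ and rescale afterwards. We will use
$$kB=2\delta(1+B),\qquad B(1-\tau)=\tau,\qquad\frac\delta\kappa\le\frac\tau2,\qquad\frac1A\le\frac{1-\tau}{1+\delta}.$$
With $h=k+\delta(1-2z)\ge k/2$, we have
$$W=2Bz(1+h),\qquad K=1+h-2\delta z,\qquad V''=B\big[\kappa(2z-1)+\delta(6z(1-z)-1)\big].$$

**The terms $E_0$ and $E_2$.** Substitution gives
$$E_0=Bz\big[2q-k^2-k\delta+2(k-1)\delta z\big]\le Bz\,[2q-k^2+k\delta]\le0 .$$
Also $W-V''=B[\kappa+\delta(1-4z+2z^2)]<B\kappa(1+\delta)$. So $\ell(W-V'')<q\kappa\tau=\frac k2(\mu^2-1)$, which means $E_2<0$.

**The term $\widetilde E_1$.** Substitution gives
$$E_1=-\tfrac12k^2B-\delta+B\delta\big(6z(1-z)-2\big)-2\kappa qBz+(\mu^2-1)(1+V)+\ell V(nW-V'').\tag{8}$$
Put $Q=k^2B/A$. We estimate the last term of (8), then $J$, then $H$.

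First,
$$nW-V''=B\big[(\kappa+\delta)(2\kappa z+1)-\delta z(4+(4n-6)z)\big]\le\tfrac32\kappa B(2\kappa z+1).$$
Since $(1-z)(2\kappa z+1)\le\frac{k+3}2$, we get
$$\ell V(nW-V'')\le Q\big(\tfrac38\delta+\tfrac9{16}\tau\big).\tag{9}$$

Second, since $1-8z+10z^2\le3$,
$$J=\tfrac14Q(1-\tau)\Big[1-4z+\frac\delta\kappa(1-8z+10z^2)\Big]\le Q\big[\tfrac14+\tfrac\tau8-(1-\tau)z\big].\tag{10}$$

Third, $Y=B(k+4qz-2zh)$. Because $2q\le h$ and $zh\le k$, we have $|Y|\le kB$. Hence
$$H\le\frac1A\Big[Bzh^2-2B\delta z^2(1+h)+2qBz+\frac{kB}2+\frac{k^2B^2}4\Big].$$
We use three facts to bound this.

* Since $4z(1-z)+(1-2z)^2=1$,
$$\frac{zh^2}{k^2}-(1-\tau)z=2\tau z(1-z)+\frac{\tau^2}4z(1-2z)^2\le\frac\tau2 .$$
* Since $(1+B)(h-\delta)=k+kB(1-z)\ge2qBz$, we have $(1+h)/A\ge1-\tau$.
* By the bound on $1/A$,
$$\frac1A\Big(\frac{kB}2+\frac{k^2B^2}4\Big)\le\frac{\delta+\delta^2(1+B)}{1+\delta}=\delta+\frac{k^2B\tau^2}{4(1+\delta)}.$$

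They give
$$H\le Q\big[(1-\tau)z+\tfrac\tau2\big]-2B\delta(1-\tau)z^2+2qBz+\delta+\frac{k^2B\tau^2}{4(1+\delta)}.\tag{11}$$

Now set
$$\mathcal R=-\tfrac12k^2B+\frac{k^2B\tau^2}{4(1+\delta)}+Q\big[\tfrac14+\tfrac38\delta+\tfrac{19}{16}\tau\big].$$
Using the bound on $1/A$ once more,
$$\mathcal R\le k^2B\left[-\frac12+\frac{\frac14+\frac{15}{16}\tau(1-\tau)+\frac38\delta}{1+\delta}\right]\le-\frac{k^2B}{64}.$$

Since $(\mu^2-1)(1+V)=\frac12\delta(1-\tau)+\delta\tau(1-z)\le\delta$, formulas (8)–(10) give
$$E_1+\max\{0,J\}\le\mathcal R .$$
Since $(\mu^2-1)V=B\delta(1-\tau)(1-z)$, formulas (8)–(11) give
$$E_1+J+H+1-\mu^2\le\mathcal R+B\delta\big[6z(1-z)-2+(1-\tau)(1-z-2z^2)\big].$$
The last bracket is affine in $\tau$. At $\tau=1$ it is at most $-\frac12$. At $\tau=0$ it equals $-1+5z-8z^2<0$. We conclude that $\widetilde E_1\le-k^2B/64$.

### 4.5. Proof of Proposition 2

Fix $I$. In both cases, replace $A$ by $A-\varepsilon$ and $\mu$ by $\mu+\varepsilon$, where $0<\varepsilon<1$. Then $E_0\le-\varepsilon$.

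The quantities above are continuous in $(B,z,\varepsilon)$, and $I\times[0,1]$ is compact. So for small $\varepsilon$ we still have $\widetilde E_1<0$ uniformly. We also still have $E_2\le0$: for $m\ge2$ because $\ell=0$, and for $m=1$ because the inequality was strict. Lemma 3 now gives $\mathcal E\le-cG$, with $c>0$ independent of $B\in I$.

For $m\ge2$, let $G_B=G$. This is a smooth function of $\sigma$ and $\cos\theta=\omega\cdot\omega'$, and it decreases in $\cos\theta$.

For $m=1$, let $G_B(\sigma,y)=G(\lambda\sigma,\lambda y)$ with $\lambda=L_B/L\ge1$. This function is even and $2L$-periodic in $y$, so it is smooth on $(\mathbb R\times S)^2$. The rescaling replaces $\mathcal E$ by $\lambda^2\mathcal E-\frac{n-2}2(\lambda^2-1)G(G+2)$, so it preserves $\mathcal E\le-cG$. Property 3 is proved in both cases.

Property 1 follows from $A\ge B$, from $(\cosh\mu\sigma-1)/\mu^2\ge\cosh\sigma-1$, from $V\le2B$, and from a lower bound on $1-z$. For $m\ge2$ we have $1-z\ge\frac13(1-\cos\theta)$. For $m=1$ we have $\Theta'\ge1$, so $1-z\ge y^2/\pi^2$.

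The first part of property 2 holds because $\mu>1$. For the second part, (7) gives $|\partial_BG_B|\le C(1+|\sigma|)G_B$ for $B\in I$. Hence
$$|\partial_B\phi_B|\le C(1+|\sigma|)\tanh(\phi_B/2)\le C'\phi_B .\qquad∎$$

## 5. Proof of Theorem A for $a=b$

Now $n=d\ge3$, and (FS) says $\alpha\le1$. Give $\Sigma$ the metric
$$\mathbf g=|x|^{2(\alpha-1)}dx^2=dr^2+\alpha^2r^2g_{\mathbb S^{d-1}},\qquad r=|x|^\alpha/\alpha .$$
It has $\mathrm{Ric}=(d-2)(1-\alpha^2)g_{\mathbb S^{d-1}}\ge0$, and the boundary has second fundamental form $\mathrm{II}\ge0$. All operators and integrals below refer to $\mathbf g$. We write $\Sigma_R=\overline\Sigma\cap\{0<r\le R\}$.

After multiplying $u$ by a constant, (1) reads $-\Delta u=n(n-2)u^{\frac{n+2}{n-2}}$. In the coordinates $r\omega$ this is a uniformly elliptic conormal problem in a Lipschitz domain. The function $u$ lies in $W^{1,2}_{loc}$, and it is a weak solution across the vertex because a point has zero capacity.

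By the Brezis–Kato argument and De Giorgi–Nash–Moser theory, $u$ is positive and Hölder continuous up to the vertex. Scaled gradient estimates for $u-u(0)$ then give $|\nabla u|\le Cr^{\beta-1}$ near the vertex, for some $\beta\in(0,1)$.

**Step 1: three subsolutions.** Put
$$v=u^{-\frac2{n-2}},\qquad P=\frac{1+\frac14|\nabla v|^2}v,\qquad E=\nabla^2v-2P\mathbf g,$$
$$\mathcal Lf=u^{-2}\operatorname{div}(u^2\nabla f)=\Delta f-\frac{n-2}v\nabla v\cdot\nabla f .$$
The equation says $\Delta v=2nP$, so $E$ is trace-free. Differentiating $vP$ and using Bochner's formula, we get the known identities (see [CFP, CP])
$$2v\nabla P=E\nabla v,\qquad 2v\,\mathcal LP=|E|^2+\mathrm{Ric}(\nabla v,\nabla v).\tag{12}$$
On the boundary, $2v\,\partial_\nu P=-\mathrm{II}(\nabla v,\nabla v)\le0$. By (12), $|\nabla P|^2\le P|E|^2/v\le2P\mathcal LP$. Hence $\mathcal L\sqrt P\ge0$ as well.

The field $r\partial_r$ has covariant derivative equal to the identity. So $f=rv_r-v$ satisfies $\nabla f=\nabla^2v(r\partial_r)$ and $\Delta f=2n(rP_r+P)$. Using (12), we obtain
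$$\mathcal L(rv_r-v)=4rP_r+2nP-2(n-2)P\,\frac{rv_r}v=\mathcal L(r^2P)-r^2\mathcal LP .$$
Consequently the function $\Xi_R=(R^2-r^2)P+rv_r-v$ satisfies
$$\mathcal L\,\Xi_R=(R^2-r^2)\mathcal LP\ge0\quad\text{in }\Sigma_R .$$
The Neumann condition is dilation invariant, so $\partial_\nu(rv_r)=0$. Thus $\partial_\nu\Xi_R\le0$ on the lateral boundary of $\Sigma_R$.

**Step 2: the vertex.** Fix $\beta'\in(1-\beta,1)$. Since $\Delta r^{-\beta'}=-\beta'(n-2-\beta')r^{-\beta'-2}$ and $\Delta u/u$ is locally bounded, the function $r^{-\beta'}/u$ is a Neumann supersolution of $\mathcal L$ near the vertex.

Suppose that $\mathcal Lf\ge0$ in $\Sigma_R$, that $\partial_\nu f\le0$ on the lateral boundary, and that $f=o(r^{-\beta'})$ as $r\to0$. Comparison with small multiples of the supersolution gives $\sup_{\Sigma_{r_0}}f=\max_{r=r_0}f$ for small $r_0$. So $f$ attains its supremum over $\Sigma_R$. The strong maximum principle and Hopf's lemma then give
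$$\sup_{\Sigma_R}f=\max_{r=R}f .$$
This applies to $f=\sqrt P$, so $P$ is bounded near the vertex. It therefore also applies to $f=\Xi_R$.

**Step 3: a sup–inf estimate.** Let $P^*(R)=\sup_{\Sigma_R}P$ and $v^*(R)=\sup_{\Sigma_R}v$. Since $|\nabla v|\le2\sqrt{Pv}$, the maximum principle for $\Xi_R$ gives, for $\rho<R$,
$$(R^2-\rho^2)P^*(\rho)\le4R\sqrt{P^*(R)v^*(R)}+v^*(R).$$
By Young's inequality,
$$P^*(\rho)\le\tfrac12P^*(R)+\frac{9\,v^*(R)}{(R-\rho)^2}.$$
Iterating along the radii $(2-(3/4)^j)R$, $j\ge0$, we obtain
$$P^*(R)\le CR^{-2}v^*(2R).\tag{13}$$

**Step 4: $P$ is constant.** Since $u$ is positive and superharmonic, comparison gives $u\ge cr^{2-n}$ for $r\ge1$. So $v^*(2R)\le CR^2$ for $R\ge1$, and (13) shows that $P$ is bounded. As $v\ge1/P$, the function $u$ is bounded too.

Estimate (13) also gives $v^*(2R)\ge cR^2$ for $R\ge1$, that is, $\inf_{\Sigma_{2R}}u\le CR^{2-n}$. The weak Harnack inequality is scale invariant on the cone, so
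$$\int_{\Sigma_{2R}}u^2\le C\int_{\Sigma_{2R}}u\le CR^n\inf_{\Sigma_{2R}}u\le CR^2 .\tag{14}$$
Test $\operatorname{div}(u^2\nabla P)\ge0$ with $\zeta^2P$, where $\zeta$ has compact support in $\overline\Sigma\setminus\{0\}$. Since $\partial_\nu P\le0$,
$$\int u^2\zeta^2|\nabla P|^2\le4(\sup P)^2\int u^2|\nabla\zeta|^2 .$$
Let $\zeta$ rise linearly from $0$ to $1$ on $\varepsilon\le r\le2\varepsilon$, and fall logarithmically from $1$ to $0$ on $R\le r\le R^2$. By (14), the right side is $O(\varepsilon^{n-2}+1/\log R)$. Letting $\varepsilon\to0$ and $R\to\infty$ shows that $P$ is constant.

**Step 5: conclusion.** By (12), $E=0$ and $\mathrm{Ric}(\nabla v,\nabla v)=0$.

If $\alpha<1$, the second identity says that $u$ is radial. The analysis of (2) in Section 2 then shows that the original solution is some $u_\lambda$.

If $\alpha=1$, that is $a=b=0$, the first identity gives $v=P|x-x_0|^2+1/P$. So the original solution is $u_\lambda(x-x_0)$. The Neumann condition says that $x_0\cdot\nu=0$ on $\partial\Sigma\setminus\{0\}$, and by convexity $\pm x_0\in\overline\Sigma$. ∎
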